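\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\td}{td}
\newcommand{\C}{{\mathscr{C}}}
\newcommand{\G}{{\mathscr{G}}}
\newcommand{\T}{{\mathscr{T}}}
\newcommand{\mA}{{\mathscr{A}}}
\newcommand{\mH}{{\mathscr{H}}}
\newcommand{\bA}{{\mathbf{A}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\FI}{{\mathrm{FI}}}
\newcommand{\mm}{{\mathfrak{m}}}

\title{Graph minor modules over Noetherian rings}
\author{Claude}
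\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the categorical graph minor conjecture of Miyata, Proudfoot, and Ramos. It is false as stated, and it becomes true over every commutative Noetherian ring once minor morphisms with the same effect on half-edges are identified. The proof is an induction with shift and derivative functors and needs no term order. We also prove that the $i$-th homology of the braid groups of any graph has regularity at most $2i$. On graphs of bounded tree-width, this homology has finitely many universal generators and bounded torsion, uniformly in the number of particles.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Robertson and Seymour \cite{RS20} proved that finite graphs are well-quasi-ordered by the minor relation. Miyata, Proudfoot, and Ramos \cite{MPR} proposed a linear version of this theorem: submodules of finitely generated modules over the graph minor category should be finitely generated. Their proof, based on the Gr\"obner theory of Sam and Snowden \cite{SS}, turned out to have a gap, and the statement is now called the \emph{categorical graph minor conjecture}; see \cite{KR}. One of its aims was to show that, in each degree, the homology of graph braid groups is generated by a finite list of graphs and has bounded torsion.

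The Gr\"obner method needs linear orders which are respected by sufficiently many morphisms, and the graph minor theorem does not supply them. There is another route to Noetherianity. Li and Yu \cite{LY} treat the category $\FI^m$ by shifting a module, passing to a derivative of smaller degree, and running the induction over a whole family of categories. The goal of this paper is to carry that idea over to graphs, and to apply it to the conjecture and to graph braid groups.

\subsection{Notation}

Let $k$ be a nonzero commutative Noetherian ring. A \emph{module} over an essentially small category $\C$ is a functor from $\C$ to $k$-modules, and tensor products are taken objectwise. A module is \emph{Noetherian} if ascending chains of submodules stabilize, or equivalently, if all its submodules are finitely generated. We call $\C$ \emph{locally Noetherian} if all finitely generated $\C$-modules are Noetherian.

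Graphs are finite, and may have loops and parallel edges. We write $V(G)$, $E(G)$, and $A(G)$ for the sets of vertices, edges, and half-edges of $G$. A \emph{minor morphism} $\phi: G \to G'$ consists of a forest $C \subseteq E(G')$, a set $Z \subseteq E(G') \setminus C$, and an isomorphism from $G$ to the graph obtained from $G'$ by deleting $Z$ and contracting $C$. It induces an injection $A(G) \to A(G')$, and each $v \in V(G)$ corresponds to a tree $\tau_v \subseteq G'$. Connected graphs and minor morphisms form a category $\G$, the opposite of the graph minor category of \cite{MPR}. The conjecture asserts that $\G$ is locally Noetherian.

Let $\overline{\G}$ be the quotient of $\G$ in which two morphisms $G \to G'$ are identified if they induce the same map on half-edges. Let $\G_w$ be the full subcategory of $\G$ on the graphs of tree-width at most $w$.

Two $\G$-modules are basic. The first is $\bA(G) = k^{A(G)}$, on which morphisms act through extension by zero. The second is the \emph{flow module}
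\begin{equation*}
\bL(G) = \bigoplus_{v \in V(G)} L_v \subseteq k^{A(G)},
\end{equation*}
where $L_v$ consists of the functions on the half-edges at $v$ whose values add up to zero. For $\ell \in \bL(G)$, we let $\phi_* \ell$ be the unique element of $\bL(G')$ which agrees with $\ell$ on the half-edges of $G$, vanishes on the deleted edges, and takes opposite values on the two halves of each contracted edge; see Lemma \ref{forests}.

A $\G$-module is of \emph{edge type} if it is a subquotient of a finite direct sum of modules $\bA^{\otimes a}$. It is of \emph{flow type} if it is a subquotient of a finite direct sum of modules $\bA^{\otimes a} \otimes \bL^{\otimes b}$.

\subsection{Noetherianity}

Our first theorem answers the conjecture.

\begin{theorem} \label{noetherianity}
Over every nonzero commutative Noetherian ring, one has:
\begin{enumerate}
\item Neither $\G$ nor $\G_3$ is locally Noetherian.
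\item Every $\G$-module of edge type is Noetherian. In particular, $\overline{\G}$ is locally Noetherian.
\end{enumerate}
\end{theorem}

\begin{remark}
Statement (1) comes from an elementary example, which we have not seen recorded. Statement (2) places no restriction on the graphs. Applied to the constant module it gives back the graph minor theorem for connected graphs, and its proof uses the labeled form of that theorem. Earlier Noetherianity results cover rooted trees \cite{Ba}, graphs of bounded first Betti number \cite{MR, PR}, and cographs \cite{KR}.
\end{remark}

\begin{corollary} \label{complexes}
For each connected graph $G$ let $\Delta(G)$ be a simplicial complex whose faces are subsets of $E(G)$, and suppose that minor morphisms send faces to faces. Then for each $i$ there is a positive integer which annihilates the torsion of $H_i(\Delta(G); \Z)$ for all $G$.
\end{corollary}

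One example is the matching complex, studied from this viewpoint by Miyata and Ramos \cite{MR}. Another is the complex of those edge sets whose deletion leaves a graph outside a fixed minor-closed class.

\subsection{Modules of flow type}

The action of a morphism on $\bL$ depends on the contracted forest, so Theorem \ref{noetherianity} does not apply to it. A triangular version of the same induction gives:

\begin{theorem} \label{flow type}
For every $w$, the restriction to $\G_w$ of a $\G$-module of flow type is Noetherian.
\end{theorem}

\begin{remark}
A bound on the first Betti number bounds the tree-width, whereas already $\G_2$ contains all series-parallel graphs. By Statement (1) of Theorem \ref{noetherianity}, the conclusion does not extend to all finitely generated $\G_w$-modules when $w \geqslant 3$.
\end{remark}

\subsection{Regularity}

Let $B_n(G)$ be the space of $n$-element subsets of a connected graph $G$ with at least one edge. It is a classifying space for the $n$-th braid group of $G$. An, Drummond-Cole, and Knudsen \cite{ADK1, ADK2} showed that inserting particles into edges makes
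\begin{equation*}
\mH_i(G; k) = \bigoplus_{n \geqslant 0} H_i(B_n(G); k)
\end{equation*}
a finitely generated graded module over the polynomial ring $k[x_e \mid e \in E(G)]$. The grading by $n$ is called the \emph{weight}.

\begin{theorem} \label{regularity}
For every such $G$, the Castelnuovo--Mumford regularity of $\mH_i(G; k)$ is at most $2i$. In particular, this module is generated in weights $\leqslant 2i$. If $k$ is a field, then $\dim_k H_i(B_n(G); k)$ is a polynomial in $n$ for $n \geqslant 2i$. For every $i$ there is a tree which needs a generator of weight $2i$.
\end{theorem}

\begin{remark}
Generators were known for $i = 1$ by Ko and Park \cite{KP}, for trees by Maci\k{a}\.{z}ek and Sawicki \cite{MS} and Ramos \cite{R}, and for planar graphs with $i = 2$ by An and Knudsen \cite{AK}. For general $i$ we know of no earlier bound independent of $G$.
\end{remark}

\subsection{Universal finite generation}

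The last two theorems combine to give:

\begin{theorem} \label{universal generation}
For all $i \geqslant 1$ and $w \geqslant 0$ there are positive integers $b$ and $\epsilon$ such that the following hold for every graph $G$ in $\G_w$ with at least one edge:
\begin{enumerate}
\item The module $\mH_i(G; \Z)$ is generated by the images of the groups $H_i(B_n(\Gamma); \Z)$, where $n \leqslant 2i$ and $\Gamma$ is a subgraph of $G$ homeomorphic to a graph with at most $b$ edges.
\item The torsion of $H_i(B_n(G); \Z)$ is annihilated by $\epsilon$ for all $n$.
\end{enumerate}
\end{theorem}

\begin{remark}
For a fixed number of particles, results of this kind were proved by Proudfoot and Ramos \cite{PR} for graphs of a given first Betti number, and by Knudsen and Ramos \cite{KR} for cographs. Remark \ref{cographs} makes the latter uniform in $n$. We do not know whether the hypothesis on tree-width can be dropped.
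\end{remark}

\subsection{Remarks}

The use of shift functors to prove Noetherianity goes back to Church, Ellenberg, Farb, and Nagpal \cite{CEFN}. From \cite{LY} we take the plan of lowering the degree by a derivative while allowing the category to change. Two modifications are needed. In place of self-embedding functors we pull back to a category of pointed objects, and we take the derivative relative to a marked subset. The marked subset does the work usually done by a term order.

The combinatorics of tree-width in Section 2 is due to Robertson and Seymour \cite{RS4} and to Geelen, Gerards, and Whittle \cite{GGW}. In the proof of Theorem \ref{regularity}, the way torsion is bounded is borrowed from work of Derksen and Sidman \cite{DS} and Conca and Herzog \cite{CH} on ideals of linear forms.

\section{Preliminary results}

\subsection{Some combinatorics}

The following lemma shows that $\phi_* \ell$ is well defined. Its uniqueness assertion also shows that $\bL$ is a functor, and that $\phi_*$ maps $L_v$ into the sum of the $L_{v'}$ with $v' \in \tau_v$.

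\begin{lemma} \label{forests}
Assign an element $\sigma_v \in k$ to each vertex of a forest, so that the sum over each tree is zero. There is a unique function on half-edges which takes opposite values on the halves of each edge and has sum $\sigma_v$ at each vertex $v$. Its values are signed sums of the $\sigma_v$, given by formulas depending only on the forest.
\end{lemma}

\begin{proof}
The values on an edge ending at a leaf are forced. Remove the leaf and use induction.
\end{proof}

We need the labeled graph minor theorem for directed graphs, with a finite set of labels; see \cite[Section 10]{RS20} and \cite[(1.7)]{RS23}.

\begin{theorem}[Robertson--Seymour] \label{labeled minors}
Let $G_1, G_2, \ldots$ be directed graphs whose edges are labeled by elements of a fixed finite set. Then there are $i < j$ such that $G_i$, with its directions and labels, can be obtained from a subgraph of $G_j$ by contracting edges.
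\end{theorem}

Next, let $\Lambda$ be a finite set of labels, each having a \emph{width} in $\{0, \ldots, q\}$. A \emph{$\Lambda$-tree} is a finite rooted tree $T$ with nodes labeled in $\Lambda$, in which each non-leaf node $t$ has an ordered pair of children $t_1, t_2$. We write $T_t$ for the subtree rooted at $t$. The subtrees at the children of the root are the \emph{branches} of $T$. A node $s$ is \emph{linked} to an ancestor $t$, possibly $s$ itself, if they have the same width and no node between them has smaller width.

Define $T \preceq T'$ recursively as follows. There must be a node $u$ of $T'$ which is linked to the root of $T'$ and has the same label as the root of $T$. Moreover, either $T$ and $T'_u$ are both single nodes, or neither is and each branch of $T$ is $\preceq$ the corresponding branch of $T'_u$. The next lemma is a form of Friedman's theorem on gap embeddings \cite{Si}. We prove the exact version that we use.

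\begin{lemma} \label{trees}
Every infinite sequence $T^1, T^2, \ldots$ of $\Lambda$-trees has terms $T^i \preceq T^j$ with $i < j$.
\end{lemma}

\begin{proof}
Call a sequence \emph{bad} if it has no such terms, and call a set \emph{good} if it contains no infinite bad sequence. Suppose that the set $\mA_0$ of all $\Lambda$-trees is not good. For $c \leqslant q+1$ we construct a set $\mA_c$ which is not good and satisfies:
\begin{itemize}
\item[(a)] its members with root width $< c$ form a good set;
\item[(b)] it contains the branches of its members with root width $\geqslant c$.
\end{itemize}
For $c = q+1$ this is a contradiction.

If the members of $\mA_c$ with root width $c$ form a good set, let $\mA_{c+1} = \mA_c$. Otherwise choose a bad sequence $T^1, T^2, \ldots$ of such members, taking each term in turn with as few nodes as possible. Let $\mA_{c+1}$ consist of the trees $T^n_u$ such that $u$ is not the root and all proper ancestors of $u$ have width $\geqslant c$. This set is contained in $\mA_c$ and satisfies (b).

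Suppose that its members with root width $c$ contain a bad sequence $U^j = T^{n_j}_{u_j}$. After dropping finitely many terms, $n_1$ is the least of the $n_j$. Each $u_j$ is linked to the root, so $T^l \preceq U^j$ implies $T^l \preceq T^{n_j}$. Hence $T^1, \ldots, T^{n_1 - 1}, U^1, U^2, \ldots$ is bad, contrary to minimality. This proves (a).

Finally, infinitely many $T^n$ have more than one node and share a root label. Their branches lie in $\mA_{c+1}$. If this set were good, Ramsey's theorem would give a subsequence in which the first branch of every term is $\preceq$ that of every later term. Comparing second branches would then give $T^i \preceq T^j$ with $i < j$. So $\mA_{c+1}$ is not good.
\end{proof}

Let $G$ be a connected graph with at least one edge. For $t \subseteq E(G)$, let $G_t$ be the subgraph formed by the edges in $t$ and their ends. Let $\partial t$ be the set of vertices common to $G_t$ and $G_{E(G) \setminus t}$. A \emph{hierarchy} on $G$ is a rooted tree whose nodes are nonempty subsets of $E(G)$, such that the root is $E(G)$, the leaves are the singletons, and each non-leaf node $t$ is the disjoint union of its children $t_1, t_2$. The width of $t$ is $|\partial t|$, and linked nodes are defined as above. Since $G$ is connected, only the root has width zero.

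\begin{lemma} \label{hierarchies}
If $G$ has tree-width at most $w$, then it has a hierarchy with all widths at most $w+1$, and a numbering of each set $\partial t$, with the following property. Whenever $s$ is linked to $t$, there are vertex-disjoint paths $P_1, \ldots, P_{|\partial t|}$, possibly of length zero and with edges in $t \setminus s$, such that $P_j$ joins the $j$-th vertex of $\partial s$ to the $j$-th vertex of $\partial t$.
\end{lemma}

\begin{proof}
The symmetric submodular function $t \mapsto |\partial t|$ has branch-width at most $w+1$ by \cite[(5.1)]{RS10}. By \cite[Theorem 2.1]{GGW}, an integer valued symmetric submodular function has a linked branch-decomposition of optimal width. Root such a decomposition at the midpoint of an edge, and discard empty and repeated sets. We get a hierarchy with widths at most $w+1$ such that
\begin{equation} \label{linked}
s \text{ is linked to } t \text{ and } s \subseteq u \subseteq t \quad \Longrightarrow \quad |\partial u| \geqslant |\partial t|,
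\end{equation}
where $u$ is an arbitrary set of edges.

Let $s$ be linked to $t$, and let $Q$ be a set of vertices meeting every path from $G_s$ to $G_{E(G) \setminus t}$. Let $u$ consist of $s$ and all edges with an end in a component of $G - Q$ which meets $G_s$. Then $s \subseteq u \subseteq t$ and $\partial u \subseteq Q$, so $|Q| \geqslant |\partial t|$ by \eqref{linked}. Menger's theorem now gives $|\partial t|$ disjoint paths from $G_s$ to $G_{E(G) \setminus t}$. When shortened as much as possible, they run from $\partial s$ to $\partial t$ and have their edges in $t \setminus s$.

Number the boundaries starting from the root. If $s$ is linked to a proper ancestor, take the nearest one and transport its numbering along such a family of paths. Otherwise number $\partial s$ arbitrarily. For a general linked pair, concatenate the families chosen for the successive nodes $u$ of the same width between $s$ and $t$. The resulting paths are disjoint, since the parts on the two sides of $u$ can meet only in $\partial u$, and every vertex of $\partial u$ is an end of a path on each side.
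\end{proof}

\subsection{Shift functors}

An \emph{indexed category} is an essentially small category $\C$ with a functor $X$ to the category of finite posets and order-preserving injections. We write $\phi(a)$ for $X(\phi)(a)$.

\begin{definition}
An indexed category is \emph{color-wqo} if, for every finite set $\Omega$ and every infinite sequence of objects $x_n$ with colorings $X(x_n) \to \Omega$, there are $i < j$ and a morphism $x_i \to x_j$ which preserves colors.
\end{definition}

\begin{definition} \label{triangular}
A $\C$-module $F$ is \emph{triangular} if it has linear forms $c_a: F(x) \to k$, $a \in X(x)$, such that for all objects $x$ and morphisms $\phi: x \to y$:
\begin{itemize}
\item[(T1)] the map $(c_a)_a: F(x) \to k^{X(x)}$ is split injective;
\item[(T2)] $c_{\phi(a)} \circ \phi_* = c_a$ for $a \in X(x)$;
\item[(T3)] for $b \in X(y)$, the form $c_b \circ \phi_*$ is a linear combination of those $c_a$ for which $b \leqslant \phi(a)$.
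\end{itemize}
\end{definition}

For instance, $x \mapsto k^{X(x)}$ with extension by zero is triangular. The partial orders are allowed to be trivial, and they are so in the proof of Theorem \ref{noetherianity}.

Let $\C^+$ be the category of triples $(x, S, a)$, where $S \subseteq X(x)$ is downward closed and $a \in S$. A morphism $(x, S, a) \to (y, S', a')$ is a morphism $\phi: x \to y$ with $\phi(S) \subseteq S'$ and $\phi(a) = a'$. We index $\C^+$ by $X(x, S, a) = X(x)$. The \emph{shift functor} $\Sigma$ is the pull-back along the forgetful functor $\C^+ \to \C$. It preserves tensor products and triangular modules.

Let $F$ be triangular and let $N$ be any $\C$-module. We also write $c_a$ for the induced map $F(x) \otimes N(x) \to N(x)$. For a submodule $W \subseteq F \otimes N$, put
\begin{equation*}
W_S(x) = \{ v \in W(x) \mid c_b(v) = 0 \text{ for all } b \notin S \}.
\end{equation*}
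The \emph{derivative} of $W$ is
\begin{equation*}
DW(x, S, a) = c_a(W_S(x)) \cong W_S(x) / W_{S \setminus \{a\}}(x).
\end{equation*}

\begin{lemma} \label{derivative}
In this situation one has:
\begin{enumerate}
\item If $\C$ is color-wqo, so is $\C^+$.
\item $DW$ is a $\C^+$-submodule of $\Sigma N$.
\item If $W \subseteq W'$ and $DW = DW'$, then $W = W'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Refine the color of each element so that it records whether the element lies in $S$ and whether it equals $a$.

(2): Let $\phi: (x, S, a) \to (y, S', a')$ and $v \in W_S(x)$. Take $b' \notin S'$. If $b' \leqslant \phi(b)$, then $\phi(b) \notin S'$ because $S'$ is downward closed. Hence $b \notin S$ and $c_b(v) = 0$. By (T3), $c_{b'}(\phi_* v) = 0$, so $\phi_* v \in W_{S'}(y)$. By (T2), $\phi_* c_a(v) = c_{a'}(\phi_* v)$, and this lies in $DW(y, S', a')$.

(3): We show $W_S(x) = W'_S(x)$ for all downward closed $S$ by induction on $|S|$. For $S = \emptyset$ both sides vanish by (T1). Otherwise let $a$ be a maximal element of $S$, and let $v' \in W'_S(x)$. By assumption there is $v \in W_S(x)$ with $c_a(v) = c_a(v')$. The set $S \setminus \{a\}$ is downward closed, so
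\begin{equation*}
v' - v \in W'_{S \setminus \{a\}}(x) = W_{S \setminus \{a\}}(x).
\end{equation*}
Thus $v' \in W_S(x)$. The case $S = X(x)$ is the assertion.
\end{proof}

\section{Noetherianity}

\subsection{A general criterion}

The derivative removes one tensor factor, and the hypothesis on the category survives shifting. This gives:

\begin{proposition} \label{criterion}
Let $\C$ be color-wqo, and let $F_1, \ldots, F_d$ be triangular $\C$-modules. Then $F_1 \otimes \cdots \otimes F_d$ is Noetherian.
\end{proposition}

\begin{proof}
We use induction on $d$, for all $\C$ at once. For $d = 0$ the module is the constant module $k$. Suppose that it has a strictly ascending chain $I^0 \subset I^1 \subset \cdots$, and choose $r_n \in I^n(x_n) \setminus I^{n-1}(x_n)$. By the hypothesis on $\C$ and Ramsey's theorem, there is an infinite set $J$ of indices such that a morphism $x_i \to x_j$ exists for all $i < j$ in $J$. Since $k$ is Noetherian, some $r_j$ with $j \in J$ lies in the ideal generated by the $r_i$ with $i \in J$ and $i < j$. All these $r_i$ lie in $I^{j-1}(x_j)$, a contradiction.

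For $d \geqslant 1$, let $N = F_2 \otimes \cdots \otimes F_d$. An ascending chain $(W^n)$ in $F_1 \otimes N$ gives an ascending chain $(DW^n)$ in $\Sigma N = \Sigma F_2 \otimes \cdots \otimes \Sigma F_d$. The latter stabilizes by Statement (1) of Lemma \ref{derivative} and the induction hypothesis. So does the former, by Statement (3) of that lemma.
\end{proof}

\subsection{Wheels}

A minor morphism from the one-point graph to $G$ is the same as a spanning tree of $G$. So the free $\G$-module $P$ on the one-point graph has the spanning trees of $G$ as a basis of $P(G)$. A morphism $\phi$ with contracted forest $C$ sends a spanning tree $\theta$ to $\phi(\theta) \cup C$.

For $n \geqslant 3$ let $O_n$ be the wheel, which consists of an $n$-cycle, called the rim, and a hub joined to all its vertices. Let $\theta_n$ be the spanning tree formed by the spokes.

\begin{lemma} \label{wheels}
If a minor morphism $\phi: O_m \to O_n$ sends $\theta_m$ to $\theta_n$, then $m = n$.
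\end{lemma}

\begin{proof}
Let $\tau_v$ be the tree containing the hub of $O_n$. Every edge of $\theta_m$ goes to a spoke, so $v$ lies on all these edges and is the hub of $O_m$. All contracted edges are spokes, so the trees of the other vertices of $O_m$ are single rim vertices. Hence $\phi$ embeds the rim of $O_m$ as a subgraph of the rim of $O_n$. This forces $m = n$.
\end{proof}

\begin{remark}
The same phenomenon occurs for topological embeddings, which are the morphisms studied in \cite{KR}. For $n \geqslant 4$, add the chords $\{2j, 2j+3\}$ to the cycle with vertex set $\Z/2n$. The result is a cubic graph, and the crossing graph of its chords is an $n$-cycle. An embedding between two such graphs which maps the distinguished cycle onto the distinguished cycle sends chords to chords, and preserves crossing and non-crossing. So the two values of $n$ agree. Hence the module with basis the set of cycles is not Noetherian, even on graphs of maximal degree three.
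\end{remark}

\subsection{Proof of Noetherianity}

\begin{proof}[A proof of Theorem \ref{noetherianity}]
(1): The submodule of $P$ generated by $\theta_3, \ldots, \theta_{n-1}$ is spanned by the spanning trees which are images of these. By Lemma \ref{wheels} it does not contain $\theta_n$. So the cyclic module $P$ is not Noetherian. Wheels have tree-width three, so the argument applies to $\G_3$ as well.

(2): Index $\G$ by $X(G) = A(G)$ with the trivial order. We check that it is color-wqo. Given a sequence of connected graphs with colored half-edges, direct each edge arbitrarily and label it by the ordered pair of colors of its halves. Theorem \ref{labeled minors} gives $i < j$, disjoint trees in $G_j$ indexed by $V(G_i)$, and edges outside these trees which represent the edges of $G_i$ with the correct colors. Since $G_j$ is connected, we can enlarge the trees, one new vertex at a time, until they cover $V(G_j)$. Contracting them and deleting all unused edges defines a color-preserving minor morphism.

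By Proposition \ref{criterion}, each $\bA^{\otimes a}$ is Noetherian, and hence so is every module of edge type. If $h_1, \ldots, h_a$ are the half-edges of $G$, then $\phi \mapsto \phi(h_1) \otimes \cdots \otimes \phi(h_a)$ embeds the free $\overline{\G}$-module on $G$ into $\bA^{\otimes a}$. Therefore finitely generated $\overline{\G}$-modules are of edge type.
\end{proof}

\begin{proof}[A proof of Corollary \ref{complexes}]
Take $k = \Z$. The oriented $i$-chains of $\Delta(G)$ form a submodule of $\bigwedge^{i+1} \Z^{E(G)}$, which is a quotient of $\bA^{\otimes (i+1)}$. So the torsion subgroups of $H_i(\Delta(G); \Z)$ form a module of edge type. It has finitely many generators, and the product of their orders annihilates it.
\end{proof}

\section{Modules of flow type}

A flow pushed forward along a minor morphism spreads over the contracted edges, so the half-edges alone do not make $\bL$ triangular. In this section we add coordinates which measure the flux through the boundaries in a hierarchy.

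\subsection{Coordinates}

Fix $w$. Consider pairs $(G, T)$, where $G$ is a graph in $\G_w$ with at least one edge and $T$ is a hierarchy with numberings as in Lemma \ref{hierarchies}. Put
\begin{equation*}
X(G, T) = A(G) \sqcup \{ (t, j) \mid t \in T, \ 1 \leqslant j \leqslant |\partial t| \}.
\end{equation*}
Order this set by declaring $h < (t, j)$ if the edge of $h$ lies in $t$, and $(s, l) < (t, j)$ if $s \subsetneq t$.

For $\ell \in \bL(G)$ and a vertex $v$, let $\sigma_{t, v}(\ell)$ be the sum of the values of $\ell$ on the half-edges of $G_t$ at $v$. It vanishes unless $v \in \partial t$. Define
\begin{equation*}
c_h(\ell) = \ell(h), \qquad c_{(t, j)}(\ell) = \sigma_{t, v}(\ell) \quad \text{for $v$ the $j$-th vertex of $\partial t$}.
\end{equation*}
These forms satisfy (T1), since $\bL(G)$ is a direct summand of $k^{A(G)}$.

The pairs $(G, T)$ are the objects of an indexed category $\T_w$. A morphism $(G, T) \to (G', T')$ consists of a minor morphism $\phi$ and an order-preserving injection $X(G, T) \to X(G', T')$ which extends the map on half-edges, such that (T2) and (T3) hold for $\bL$. These conditions are closed under composition. By construction $\bL$ is a triangular $\T_w$-module. So is $\bA$, with $c_h$ the evaluation at $h$ and $c_{(t, j)} = 0$.

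\begin{proposition} \label{enough morphisms}
The indexed category $\T_w$ is color-wqo.
\end{proposition}

\begin{proof}
Given a colored object $(G, T)$, label the nodes of $T$ as follows. For a leaf $\{e\}$, order the two halves of $e$ arbitrarily. Record whether $e$ is a loop and, for each half, its color and the number of its vertex in $\partial \{e\}$, if it has one. For a non-leaf $t$, record the widths of $t, t_1, t_2$, all coincidences among the numbered vertices of $\partial t, \partial t_1, \partial t_2$, and the colors of the elements $(t_1, j)$ and $(t_2, j)$. Only finitely many labels are possible. The graphs $G_{t_1}$ and $G_{t_2}$ meet in $\partial t_1 \cap \partial t_2$, and $\partial t \subseteq \partial t_1 \cup \partial t_2$. So the label of $t$ determines how $G_t$, with its numbered boundary, is glued from $G_{t_1}$ and $G_{t_2}$.

By Lemma \ref{trees}, it suffices to construct a color-preserving morphism $(G, T) \to (G', T')$ when $T \preceq T'$. Unwinding the definition of $\preceq$, we get nodes $t^- \subseteq t^+$ of $T'$ for each $t \in T$ such that:
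\begin{itemize}
\item $t^-$ is linked to $t^+$ and has the same label as $t$;
\item $(t_1)^+$ and $(t_2)^+$ are the first and second children of $t^-$, if $t$ is not a leaf;
\item $t^+$ is the root if $t$ is the root.
\end{itemize}
The sets $t^+ \setminus t^-$ for $t \in T$, together with the singletons $t^-$ for leaves $t$, partition $E(G')$.

\emph{Step 1: the minor morphism.} Let $Y_t$ be the graph formed by the edges of $t^+ \setminus t^-$, their ends, and the vertices of $\partial t^- \cup \partial t^+$. A vertex of $Y_t$ incident to an edge outside $Y_t$ lies in $\partial t^- \cup \partial t^+$. Since $G'$ is connected, every component of $Y_t$ meets this set. Hence the paths of Lemma \ref{hierarchies} extend to a spanning forest of $Y_t$ with $|\partial t|$ trees, the $j$-th of which contains the $j$-th vertices of $\partial t^-$ and $\partial t^+$. Let $C$ be the union of these forests, and let $Z$ be the set of all remaining edges of the graphs $Y_t$.

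For $u = t^-$ and $u = t^+$ we claim the following.
\begin{itemize}
\item[$(*)$] The edges $C \cap u$ form a forest on the vertex set of $G'_u$, and each of its trees contains at most one vertex of $\partial u$. Contracting it and deleting $Z \cap u$ turns $G'_u$ into $G_t$, compatibly with the numberings and with the ordered half-edges at the leaves.
\end{itemize}
We argue from the leaves to the root. If $t$ is a leaf, $(*)$ for $t^-$ follows from the equality of labels. Otherwise $G'_{t^-}$ is glued from $G'_{(t_1)^+}$ and $G'_{(t_2)^+}$ by the rule that glues $G_t$ from $G_{t_1}$ and $G_{t_2}$. Each tree on either side contains at most one boundary vertex. So the gluing creates no cycle and joins no two boundary vertices, which gives $(*)$ for $t^-$. Next, $G'_{t^+}$ is the union of $G'_{t^-}$ and $Y_t$, which meet exactly in $\partial t^-$. The $j$-th tree of $Y_t$ is attached at the $j$-th vertex of $\partial t^-$ and nowhere else, which gives $(*)$ for $t^+$.

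At the root, $(*)$ provides a minor morphism $\phi: G \to G'$. Extend its action on half-edges by $(t, j) \mapsto (t^+, j)$. This is an order-preserving injection. It preserves colors, because the color of a half-edge is recorded at its leaf and the color of $(t, j)$ is recorded at the parent of $t$.

\emph{Step 2: condition (T2).} For half-edges it holds by the definition of $\phi_*$. Let $\ell \in \bL(G)$ and $\ell' = \phi_* \ell$. We show that
\begin{equation} \label{flux}
c_{(t^+, j)}(\ell') = c_{(t^-, j)}(\ell') = c_{(t, j)}(\ell).
\end{equation}
Let $u = t^{\pm}$, and let $\tau$ be the tree in $(*)$ containing the $j$-th vertex of $\partial u$. Add the values of $\ell'$ on all half-edges of $G'_u$ at vertices of $\tau$. The other vertices of $\tau$ lie outside $\partial u$ and contribute zero, so the total is $c_{(u, j)}(\ell')$. On the other hand, deleted edges contribute zero, and the halves of a contracted edge cancel. The remaining half-edges are those of $G_t$ at the $j$-th vertex of $\partial t$, so the total is also $c_{(t, j)}(\ell)$.

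\emph{Step 3: condition (T3).} Let $U_t$ be the span of the linear forms $c_{(t, j)}$ on $\bL(G)$. By \eqref{flux}, each form $\ell \mapsto \sigma_{t^{\pm}, v}(\ell')$ lies in $U_t$. The restriction of $\ell'$ to $Y_t$ is supported on the chosen forest, and its sum at a vertex $v$ is $\sigma_{t^+, v}(\ell') - \sigma_{t^-, v}(\ell')$. By Lemma \ref{forests}, $c_h \circ \phi_* \in U_t$ for every half-edge $h$ of $Y_t$. As $h < (t^+, j)$ for all $j$, this proves (T3) for such $h$. The other half-edges of $G'$ are covered by (T2).

Finally, consider $b = (u, l) \in X(G', T')$. Choose a minimal $t \in T$ with $u \subseteq t^+$. If $u = t^+$, then (T2) applies. Otherwise $b < (t^+, j)$ for all $j$. By minimality $u$ is not a proper subset of $t^-$, so it either contains $t^-$ or is disjoint from it. Thus $c_b(\ell')$ is a sum of values of $\ell'$ on half-edges of $Y_t$, plus possibly a term $\sigma_{t^-, v}(\ell')$. Hence $c_b \circ \phi_* \in U_t$, as required.
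\end{proof}

\subsection{A proof of Theorem \ref{flow type}}

\begin{proof}[A proof of Theorem \ref{flow type}]
It suffices to treat $\bA^{\otimes a} \otimes \bL^{\otimes b}$. An ascending chain of $\G_w$-submodules pulls back to an ascending chain of $\T_w$-submodules, which stabilizes by Propositions \ref{criterion} and \ref{enough morphisms}. By Lemma \ref{hierarchies}, every object of $\G_w$ other than the one-point graph comes from $\T_w$. On the one-point graph the chain stabilizes because $k$ is Noetherian.
\end{proof}

\section{Homology of graph braid groups}

\subsection{A chain model}

Let $R = k[x_1, \ldots, x_r]$ with its standard grading. Suppose that we are given finitely many free $k$-modules $L_v$ of finite rank with linear maps $\delta: L_v \to R_1$. Form the complex of graded $R$-modules
\begin{equation} \label{complex}
K = \bigotimes_v \big( L_v \otimes_k R(-1) \xrightarrow{\ \delta\ } R \big),
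\end{equation}
where each factor sits in homological degrees $1$ and $0$ and the tensor product is over $R$.

For a graph $G$ we take $R = k[x_e \mid e \in E(G)]$ and the modules $L_v$ of the introduction, and let $\delta$ send each half of an edge $e$ to $x_e$. The result $K(G)$ is the reduced \'Swi\k{a}tkowski complex. We use the following theorem of \cite{ADK1, ADK2}: if $G$ has no isolated vertices, there is an isomorphism of graded $R$-modules
\begin{equation} \label{model}
\mH_i(G; k) \cong H_i(K(G)),
\end{equation}
natural with respect to inclusions of subgraphs.

\begin{lemma} \label{homology is of flow type}
For fixed $i$ and $n$, the assignment $G \mapsto H_i(K(G))_n$ is a $\G$-module of flow type.
\end{lemma}

\begin{proof}
The halves of a contracted edge cancel under $\delta$, so $\delta$ commutes with minor morphisms. Hence the Koszul complex $R \otimes \bigwedge \bL(G)$ is a functor on $\G$. Its subcomplex $K(G)$ is spanned over $R$ by the products $\ell_1 \wedge \cdots \wedge \ell_i$ with $\ell_j \in L_{v_j}$ for distinct vertices $v_j$. This subcomplex is preserved because the trees $\tau_{v_j}$ are disjoint. Its part of degree $i$ and weight $n \geqslant i$ is a subquotient of $\bA^{\otimes (n-i)} \otimes \bL^{\otimes i}$, and it is zero in weights $n < i$.
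\end{proof}

\subsection{A proof of Theorem \ref{regularity}}

Let $\mm = (x_1, \ldots, x_r)$. For a finitely generated graded $R$-module $M$, let $\td_p(M)$ be the largest degree in which $H^p_{\mm}(M)$ is nonzero, or $-\infty$ if there is none. Put $\reg(M) = \max_p \{\td_p(M) + p\}$. A linear form is \emph{filter-regular} on $M$ if it is a nonzerodivisor on $M / H^0_{\mm}(M)$. We use the following standard facts, valid over a Noetherian base ring; see \cite{BS}.
\begin{itemize}
\item[(R1)] $M$ is generated in degrees $\leqslant \reg(M)$.
\item[(R2)] If $M' \subseteq M$, then $\reg(M') \leqslant \max \{ \reg(M), \, \reg(M/M') + 1 \}$.
\item[(R3)] If $x$ is filter-regular on $M$, then $\td_p(M) + p \leqslant \reg(M/xM)$ for $p \geqslant 1$.
\item[(R4)] Regularity can be computed locally on $k$. It is unchanged by faithfully flat extension of $k$ and by passing from $M$ to the $R[y]$-module $M[y]$. If $x_r M = 0$, it is the same over $R$ and over $R/(x_r)$.
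\end{itemize}

\begin{proposition} \label{linear complexes}
In \eqref{complex}, suppose that $U_J = \sum_{v \in J} \delta(L_v)$ is a direct summand of $R_1$ for every set $J$ of indices. Then $\reg H_i(K) \leqslant 2i$ for all $i \geqslant 0$.
\end{proposition}

\begin{proof}
We use induction on $r + i$, for all $k$ and all such families at once. If $r = 0$, then $H_i(K)$ lives in degree $i$, so let $r \geqslant 1$. By (R4) we may assume that $k$ is local with maximal ideal $\mathfrak{n}$ and infinite residue field.

Put $U = \sum_v \delta(L_v)$. If $U \neq R_1$, choose the variables so that $U$ lies in the span of $x_1, \ldots, x_{r-1}$. Then $K$ is obtained by adjoining $x_r$ to a complex of the same kind, and induction applies. So assume $U = R_1$. Then $H_0(K) = k$, and we may assume $i \geqslant 1$. Write $H_j = H_j(K)$.

Consider the submodules $U_J \neq R_1$, and the submodules $\mathfrak{p} \cap R_1$ for the associated primes $\mathfrak{p} \not\supseteq \mm$ of $H_i$ and $H_{i-1}$. By Nakayama's lemma their images in $R_1 / \mathfrak{n} R_1$ are proper subspaces. Choose $x \in R_1$ whose image avoids all of them. Then $x$ is filter-regular on $H_i$ and $H_{i-1}$, it is part of a basis of $R_1$, and each $U_J + kx$ is a direct summand. So the induction hypothesis applies to $K/xK$ over $R/(x)$. There is an exact sequence
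\begin{equation*}
0 \to H_i / x H_i \to H_i(K/xK) \to (0 :_{H_{i-1}} x)(-1) \to 0.
\end{equation*}
The last term is contained in $H^0_{\mm}(H_{i-1})(-1)$, which by induction vanishes in degrees $> 2i-1$. By (R2), $\reg(H_i / xH_i) \leqslant 2i$. By (R3), it remains to show that $Q = H^0_{\mm}(H_i)$ vanishes in degrees $> 2i$. Since $x$ is filter-regular, $Q/xQ$ embeds in $H^0_{\mm}(H_i / xH_i)$. Therefore
\begin{equation} \label{divisible}
Q_{n+1} = x Q_n \quad \text{for } n \geqslant 2i.
\end{equation}

Fix $v$, and let $K^v$ be the complex \eqref{complex} with the $v$-th factor omitted. Then $K$ is the cone of the multiplication map $L_v \otimes K^v(-1) \to K^v$, and we get an exact sequence
\begin{equation*}
0 \to H_i(K^v) / \delta(L_v) H_i(K^v) \to H_i \to L_v \otimes H_{i-1}(K^v)(-1).
\end{equation*}
By induction, the $\mm$-torsion of the last term vanishes in degrees $\geqslant 2i$. So for $n \geqslant 2i$ the module $Q_n$ lies in the first term, and is annihilated by $\delta(L_v)$. This holds for every $v$, and $U = R_1$, so $xQ_n = 0$. Now \eqref{divisible} gives $Q_{n+1} = 0$.
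\end{proof}

\begin{proof}[A proof of Theorem \ref{regularity}]
For $K(G)$, each $U_J$ is spanned by certain differences $x_e - x_f$. Thus $R_1 / U_J$ is free on a set of equivalence classes of edges, and $U_J$ is a direct summand. The bounds on regularity and on generators follow from \eqref{model}, Proposition \ref{linear complexes}, and (R1).

For any edge $e$, the complex $K(G)$ is obtained by adjoining the variable $x_e$ to a complex over the subring generated by the differences. So $x_e$ is a nonzerodivisor on $H_i(K(G))$, and $H^0_{\mm}$ of this module vanishes. Its other local cohomology modules vanish in degrees $\geqslant 2i$. Over a field, the Grothendieck--Serre formula shows that the Hilbert function equals the Hilbert polynomial in that range.

Finally, let $G$ be a tree with $i$ vertices of degree three and all other vertices of degree one. It has $2i + 1$ edges, and $\delta$ maps $\bigoplus_v L_v$ isomorphically onto a summand of rank $2i$. Hence $K(G)$ is the tensor product over $k$ of a polynomial ring in one variable and $i$ copies of the complex $(y, z): k[y, z](-1)^2 \to k[y, z]$. The kernel of this map is $k[y, z](-2)$, so $H_i(K(G)) \cong R(-2i)$.
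\end{proof}

\subsection{A proof of Theorem \ref{universal generation}}

\begin{proof}[A proof of Theorem \ref{universal generation}]
Take $k = \Z$. By Lemma \ref{homology is of flow type} and Theorem \ref{flow type}, the $\G_w$-module $M^n: G \mapsto H_i(K(G))_n$ is Noetherian for each $n$.

(1): Choose $b_0 \geqslant 1$ such that $M^0, \ldots, M^{2i}$ are generated on graphs with at most $b_0$ edges. By Theorem \ref{regularity}, $\mH_i(G; \Z)$ is generated by classes $\phi_* z$ of weight at most $2i$, where $\phi: G_0 \to G$ and $1 \leqslant |E(G_0)| \leqslant b_0$.

For such a $\phi$, mark the vertices of $G$ which carry half-edges of $G_0$. Let $\Gamma$ consist of the edges coming from $G_0$ and, in each $\tau_v$, the smallest subtree containing its marked vertices. This subtree has at most $\deg(v)$ marked vertices, and they include all its leaves. So it has at most $2 \deg(v)$ edges once its unmarked vertices of degree two are suppressed. Thus $\Gamma$ is homeomorphic to a graph with at most $5 b_0$ edges. By Lemma \ref{forests}, all flows $\phi_* \ell$ are supported on $\Gamma$, so $\phi_*$ maps $K(G_0)$ into $K(\Gamma) \subseteq K(G)$. By the naturality of \eqref{model}, we can take $b = 5 b_0$.

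(2): The torsion subgroups of $M^n$ form a submodule, which is finitely generated. So one positive integer $\epsilon$ annihilates the torsion of $M^n(G)$ for all $G$ in $\G_w$ and all $n \leqslant 2i+2$.

Now fix $G$. The torsion subgroup of $H_i(K(G))$ is a finitely generated $R$-module, so it is annihilated by some integer $m \geqslant 2$. It is therefore the image of the Bockstein map
\begin{equation*}
H_{i+1}(K(G) \otimes \Z/m) \to H_i(K(G)),
\end{equation*}
which is $R$-linear and preserves weights. By Theorem \ref{regularity} over the ring $\Z/m$, the source is generated in weights $\leqslant 2i+2$. So is the image, and hence $\epsilon$ annihilates it.
\end{proof}

\begin{remark} \label{cographs}
The theorem also holds for some classes of unbounded tree-width. Consider a category of connected simple graphs and subgraph embeddings, indexed by $V(G)$ with the trivial order, and suppose that it is color-wqo. Connected cographs have this property, by Kruskal's theorem for labeled cotrees. The module $G \mapsto H_i(K(G))_n$ is a subquotient of $(\Z^{V(G)})^{\otimes 2n}$, so it is Noetherian by Proposition \ref{criterion}. The above proof then applies, with $\Gamma$ the image of $G_0$.
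\end{remark}

\section{Questions and further remarks}

We close with three problems which the above arguments leave open.

\subsection{Unbounded tree-width}

Are modules of flow type Noetherian on all of $\G$? A positive answer would remove the hypothesis on tree-width from Theorem \ref{universal generation}. Because Theorem \ref{regularity} holds for all graphs, it would be enough to prove Statement (1) of that theorem in each weight $n \leqslant 2i$, and Statement (2) in each weight $n \leqslant 2i+2$.

\subsection{Polynomial coefficients}

Let $\C$ be color-wqo. Does the functor $x \mapsto k[y_a \mid a \in X(x)]$ satisfy the ascending chain condition on ideals? Proposition \ref{criterion} handles each degree separately, but the number of shifts that it uses grows with the degree.

\subsection{Effective bounds}

The integers $b$ and $\epsilon$ in Theorem \ref{universal generation} come from Lemma \ref{trees} and are not explicit. Shift functors yield explicit bounds for $\FI$-modules, and it would be interesting to obtain such bounds here.

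\begin{thebibliography}{99}

\bibitem{ADK1} B. H. An, G. C. Drummond-Cole, B. Knudsen, \emph{Subdivisional spaces and graph braid groups}, Doc. Math. 24 (2019).

\bibitem{ADK2} B. H. An, G. C. Drummond-Cole, B. Knudsen, \emph{Edge stabilization in the homology of graph braid groups}, Geom. Topol. 24 (2020).

\bibitem{AK} B. H. An, B. Knudsen, \emph{On the second homology of planar graph braid groups}, J. Topol. 15 (2022).

\bibitem{Ba} D. Barter, \emph{Noetherianity and rooted trees}, arXiv:1509.04228.

\bibitem{BS} M. Brodmann, R. Sharp, \emph{Local cohomology}, second edition, Cambridge University Press, 2013.

\bibitem{CEFN} T. Church, J. Ellenberg, B. Farb, R. Nagpal, \emph{FI-modules over Noetherian rings}, Geom. Topol. 18 (2014).

\bibitem{CH} A. Conca, J. Herzog, \emph{Castelnuovo--Mumford regularity of products of ideals}, Collect. Math. 54 (2003).

\bibitem{DS} H. Derksen, J. Sidman, \emph{A sharp bound for the Castelnuovo--Mumford regularity of subspace arrangements}, Adv. Math. 172 (2002).

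\bibitem{GGW} J. Geelen, A. Gerards, G. Whittle, \emph{Branch-width and well-quasi-ordering in matroids and graphs}, J. Combin. Theory Ser. B 84 (2002).

\bibitem{KR} B. Knudsen, E. Ramos, \emph{Robertson's conjecture and universal finite generation in the homology of graph braid groups}, Selecta Math. 30 (2024).

\bibitem{KP} K. H. Ko, H. W. Park, \emph{Characteristics of graph braid groups}, Discrete Comput. Geom. 48 (2012).

\bibitem{LY} L. Li, N. Yu, \emph{$\FI^m$-modules over Noetherian rings}, J. Pure Appl. Algebra 223 (2019).

\bibitem{MS} T. Maci\k{a}\.{z}ek, A. Sawicki, \emph{Homology groups for particles on one-connected graphs}, J. Math. Phys. 58 (2017).

\bibitem{MPR} D. Miyata, N. Proudfoot, E. Ramos, \emph{The categorical graph minor theorem}, arXiv:2004.05544.

\bibitem{MR} D. Miyata, E. Ramos, \emph{The graph minor theorem in topological combinatorics}, Adv. Math. 430 (2023).

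\bibitem{PR} N. Proudfoot, E. Ramos, \emph{The contraction category of graphs}, Represent. Theory 26 (2022).

\bibitem{R} E. Ramos, \emph{Stability phenomena in the homology of tree braid groups}, Algebr. Geom. Topol. 18 (2018).

\bibitem{RS4} N. Robertson, P. Seymour, \emph{Graph minors IV. Tree-width and well-quasi-ordering}, J. Combin. Theory Ser. B 48 (1990).

\bibitem{RS10} N. Robertson, P. Seymour, \emph{Graph minors X. Obstructions to tree-decomposition}, J. Combin. Theory Ser. B 52 (1991).

\bibitem{RS20} N. Robertson, P. Seymour, \emph{Graph minors XX. Wagner's conjecture}, J. Combin. Theory Ser. B 92 (2004).

\bibitem{RS23} N. Robertson, P. Seymour, \emph{Graph minors XXIII. Nash-Williams' immersion conjecture}, J. Combin. Theory Ser. B 100 (2010).

\bibitem{SS} S. Sam, A. Snowden, \emph{Gr\"obner methods for representations of combinatorial categories}, J. Amer. Math. Soc. 30 (2017).

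\bibitem{Si} S. Simpson, \emph{Nonprovability of certain combinatorial properties of finite trees}, in: Harvey Friedman's research on the foundations of mathematics, North-Holland, 1985.

\end{thebibliography}

\end{document}
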